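# Minimal surfaces in a Brownian environment at the critical dimension: Gaussian limit and the renormalization fixed point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground state of a four-dimensional harmonic surface in a Brownian (random-field) environment of arbitrary fixed strength. We prove that the height at a typical site of a box of side $L$, divided by $(\log L)^{1/3}$, converges to a Gaussian law with an explicit variance. We also prove that the renormalized force correlator converges to the cusped fixed point predicted by Fisher's functional renormalization group. Both limits depend on the environment through a single number. The proof is non-perturbative. It rests on an exact formula for force correlations and on the log-concavity of the law of the ground state.

## 1. Introduction

An elastic surface in a random environment settles in the position that minimizes the sum of its elastic and potential energies. Dembin, Elboim, Hadas and Peled [DEHP] began the rigorous study of the geometry of such surfaces in general dimension. For fractional Brownian environments, Dembin, Elboim and Peled [DEP] found the fluctuation exponents in dimensions $d\le3$ and proved localization for $d\ge5$. In the critical dimension $d=4$ they showed, for a Brownian environment, that the typical height in a box of side $L$ lies between $(\log\log L)^{1/3}$ and $(\log L)^{5/3}$.

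Dimension four is the base point of the physical theory of these surfaces, the functional renormalization group. That theory predicts that the effective disorder becomes weak at large scales, however strong it is at the lattice scale, and converges to a universal, non-analytic fixed point. We prove this prediction for random-field environments and deduce the limit law of the height.

### 1.1. The model

For $x\in\mathbb Z^4$ and $u\in\mathbb R$ let
$$\eta_x(u)=\lambda W_x(u)+\int_0^uF_x(v)\,dv .$$
Here $\lambda>0$ and the $W_x$ are two-sided standard Brownian motions. The $F_x$ are stationary centered Gaussian processes with continuous paths, whose common covariance $\Gamma$ is nonincreasing and integrable on $[0,\infty)$. All these processes are independent. The choice $F=0$ gives the Brownian environment of [DEP]. Put
$$p(u)=\frac{\lambda^2}{2}\operatorname{sgn}u+\int_0^u\Gamma,\qquad I=p(\infty).$$
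Then $\operatorname{Var}(\eta_x(u)-\eta_x(v))=2\int_0^{|u-v|}p$, and $p$ is odd and is concave on $[0,\infty)$.

The *surface in a box*, $\varphi^{\Lambda_L}$, vanishes outside $\Lambda_L=\{-L,\dots,L\}^4$ and minimizes
$$\tfrac12\sum_{x\sim y}(\varphi_x-\varphi_y)^2+\sum_{x\in\Lambda_L}\eta_x(\varphi_x).$$

The *confined surface* $\varphi^t(u)$ is defined on the torus $\mathbb T=(\mathbb Z/N\mathbb Z)^4$, where $N\ge e^{2t}$ is a power of two. It minimizes the same energy plus $\frac12e^{-2t}\sum_x(\varphi_x-u)^2$. We call $e^{-t}$ its mass. Following Le Doussal [LD], the *renormalized force correlator* is
$$\Delta_t(u)=\frac{e^{-4t}}{|\mathbb T|}\operatorname{Cov}\Big(\sum_x\varphi_x^t(u),\sum_x\varphi^t_x(0)\Big).$$

### 1.2. Main results

Define $y:[0,\infty)\to(0,1]$ and the associated constants by
$$y(v)-1-\log y(v)=\frac{v^2}2,\qquad\omega=\int_0^\infty y\approx1.096,\qquad\kappa=\frac1{8\pi^2},\qquad\ell_t=\Big(\frac{3\kappa It}{\omega}\Big)^{1/3}.$$

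**Theorem 1.1 (height in a box).** There are sets $\Lambda_L'\subset\Lambda_L$ with $|\Lambda_L\setminus\Lambda_L'|\le(\log L)^{-3}|\Lambda_L|$ such that, for any $x_L\in\Lambda_L'$,
$$\varphi^{\Lambda_L}_{x_L}/\ell_{\log L}\longrightarrow\mathcal N(0,\tfrac12)$$
in law and with all moments. Moreover,
$$\frac1{|\Lambda_L|}\sum_x\mathbb E\big(\varphi_x^{\Lambda_L}\big)^2\sim\frac12\Big(\frac{3I\log L}{8\pi^2\omega}\Big)^{2/3}.$$

For the Brownian environment of [DEP] with $\lambda=1$ we have $I=1/2$, and the right side is about $0.0335(\log L)^{2/3}$.

**Theorem 1.2 (the fixed point).** As $t\to\infty$, uniformly in $N$,
$$\frac{\omega\ell_t}{I}\,\Delta_t(\ell_tv)\longrightarrow y(|v|)$$
in $L^1(\mathbb R)$, and uniformly on $\{|v|\ge v_0\}$ for every $v_0>0$.

Since $y'(0+)=-1$, the limit has a linear cusp at the origin.

**Theorem 1.3 (heights at all scales).** Fix $\tau\in[0,1]$. The average of $\varphi^t(0)/\ell_t$ over a cube of side $\lfloor e^{\tau t}\rfloor$ converges, in law and with all moments, to $\mathcal N(0,\frac12(1-\tau^{2/3}))$.

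We do not treat other Hurst parameters, higher codimension or short-range environments. Theorem 1.2 makes no claim about the single value $\Delta_t(0)$.

### 1.3. Predictions and earlier work

The roughness exponent $(4-d)/3$ for random-field disorder is due to Grinstein–Ma [GM] and Villain [V]. Fisher [F] introduced the functional renormalization group. In dimension four it gives the equation
$$\partial_t\Delta=-\frac\kappa2\,\partial_u^2\big(\Delta(0)-\Delta\big)^2,\tag{1.1}$$
whose self-similar solution in the random-field class is
$$\Delta^*_t(u)=\frac{I}{\omega\ell_t}\,y(|u|/\ell_t).$$
See also [LWC]. Emig and Nattermann [EN] predicted the height $(\log L)^{1/3}$. The cusp was interpreted through shocks in [BBM] and observed numerically in [MLW]. The field-theoretic derivations of (1.1) are formal expansions in a non-analytic coupling function.

On the rigorous side, Otto, Palmieri and Wagner [OPW, OP] used coarse-graining to find the energy asymptotics of curves in a Brownian potential. Ben Arous and Kivimae [BK] studied the limit of infinite codimension.

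Two of our tools have precedents for a single site. Balabdaoui and Wellner [BW] proved that Chernoff's density is log-concave; see also [ZZ]. The one-site case of our main identity relates the variance of that density to the intensity of the jump process studied by Groeneboom [G]. The shift symmetry (2.1) is the statistical tilt symmetry of the physics literature, and is also the basis of [DEHP, DEP].

### 1.4. Reader's guide

Section 2 proves the main identity and log-concavity. Section 3 shows that, inside a large cube, the surface is close to a confined surface centered at its own local average. Averages over nested cubes are therefore martingales with identifiable conditional variances.

Section 4 expresses these variances through $\Delta_t$. The main difficulty there is to exclude an additional force carried by clusters of nearby shocks. Section 5 derives (1.1) in the limit, proves that $\Delta^*$ is the only possible limit, and deduces the theorems.

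## 2. Main identity and first consequences

### 2.1. Notation

We write $(\cdot,\cdot)$ for the $\ell^2$ inner product, and $\operatorname{avg}_B\chi$ or $\chi_B$ for the average of $\chi$ over $B$. Constants $C,c$ may depend on the law of $\eta$.

Let $A$ be a positive definite matrix indexed by a finite set $\Lambda$. For $w\in\mathbb R^\Lambda$, let $\varphi(w)$ be the minimizer and $\mathcal E(w)$ the minimum of
$$\tfrac12(\chi-w,A(\chi-w))+\sum_x\eta_x(\chi_x).$$
We call $Aw$ the *source* and $f(w)=A(\varphi(w)-w)$ the *force*. Boundary values can be absorbed into the source. Minimizers exist and have all moments, as in [DEP, Section 5].

Since $\eta$ has stationary increments, for deterministic $w_0$,
$$\big(\varphi(w_0+w)-w_0\big)_w\overset d=\big(\varphi(w)\big)_w .\tag{2.1}$$
The function $\mathcal E(w)-\frac12(w,Aw)$ is concave, so the minimizer is unique for almost every $w$. By (2.1) it is almost surely unique for each fixed $w$. We have $\nabla\mathcal E=-f$, and $\mathbb E\,\mathcal E(w)$ does not depend on $w$. Reflection symmetry gives $\mathbb E\varphi(w)=w$. When $w$ is random we take the largest minimizer.

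Suppose that the off-diagonal entries of $A$ are nonpositive, so that the energy is submodular. Call $\chi$ a *subsolution* in $U$ if decreasing it at sites of $U$ cannot lower its energy. Submodularity gives the **comparison principle**: a subsolution lies below the largest minimizer in $U$ for any larger source and boundary values. In particular, $\varphi(w)$ is monotone in the source.

### 2.2. Main identity

**Proposition 2.1.** For all $w,w'$ and $x$,
$$\mathbb E\big[f_x(w)\,(\mathcal E(w)-\mathcal E(w'))\big]=\mathbb E\,p\big(\varphi_x(w')-\varphi_x(w)\big).\tag{2.2}$$
Consequently, for every $g\in\mathbb R^\Lambda$,
$$\frac d{da}\,\mathbb E\,p\big(\varphi_x(w'+ag)-\varphi_x(w)\big)=\mathbb E\big[f_x(w)\,(g,f(w'+ag))\big].\tag{2.3}$$

*Proof.* First mollify $\eta$ with an even kernel. Then $p$ becomes a smooth odd function $\tilde p$, and
$$\operatorname{Cov}(\eta'_x(a),\eta_x(b)-\eta_x(b'))=\tilde p(b-a)-\tilde p(b'-a).$$
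At inverse temperature $\beta$, take independent Gibbs samples $\chi,\bar\chi$ for $w$ and $\chi'$ for $w'$. Let $Z$ be the free energy at $w'$ minus that at $w$. Gaussian integration by parts gives
$$\mathbb E[\langle\eta'_x(\chi_x)\rangle Z]=\mathbb E\langle\tilde p(\chi'_x-\chi_x)-\tilde p(\bar\chi_x-\chi_x)\rangle+\beta\,\mathbb E[Z\langle\tilde p(\bar\chi_x-\chi_x)\rangle].$$
The terms containing $\bar\chi$ vanish because $\tilde p$ is odd. Integration by parts in $\chi_x$ gives $\langle\eta_x'(\chi_x)\rangle=-\langle(A(\chi-w))_x\rangle$. Removing the mollification yields (2.2) at positive temperature.

Now let $\beta\to\infty$. Only the event $\varphi_x(w)=\varphi_x(w')=v$ needs care, because $p$ jumps at zero. Given all the disorder except $W_x$, the point $v$ minimizes $\lambda W_x$ plus a locally Lipschitz function. On both sides of a local minimum, Brownian motion is locally equivalent to a three-dimensional Bessel process [RY]. By the Cameron–Martin theorem, it follows that $\eta_x(v+a)-\eta_x(v)\ge|a|^{2/3}$ for all small $a$.

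Both Gibbs marginals at $x$ have the form $\exp(-\beta\eta_x-\beta V)$, with $V$ locally Lipschitz uniformly in $\beta$. They therefore concentrate within $\beta^{-5/4}$ of $v$, where their ratio is constant up to a factor $1+o(1)$. Hence $\langle p(\chi'_x-\chi_x)\rangle\to0=p(0)$. This proves (2.2). The right side of (2.3) is continuous in $a$, and (2.3) follows by differentiation. ∎

### 2.3. Log-concavity

The potential seen from the surface is
$$\zeta_x(v)=\eta_x(\varphi_x+v)-\eta_x(\varphi_x)+f_xv .$$
By (2.1), its law does not depend on $w$.

**Proposition 2.2.**

(a) The law of $\varphi(w)$ is log-concave.

(b) If $A\le A'$, the law of $\zeta$ under $A$ is at most $\det A'/\det A$ times its law under $A'$.

*Proof.* Take $w=0$ and minimize over a uniformly translated copy of $\epsilon\mathbb Z^\Lambda$. A point $\varphi$ of this lattice is the minimizer exactly when
$$\tfrac12(X,AX)+(A\varphi,X)+\sum_x\tilde\eta_x(X_x)\ge0\qquad\text{for all }X\in\epsilon\mathbb Z^\Lambda,$$
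where $\tilde\eta_x=\eta_x(\varphi_x+\cdot)-\eta_x(\varphi_x)$. For deterministic $\varphi$, the process $\tilde\eta$ has the law of $\eta$. Hence the joint law of $(f,\tilde\eta)$ at the minimizer is
$$(\epsilon^{|\Lambda|}\det A)^{-1}\,\mathbf 1_{\mathcal K_A}\,df\otimes\mathbb P(d\tilde\eta),$$
where $\mathcal K_A$ is the set of pairs $(f,\tilde\eta)$ satisfying the inequalities above with $f=A\varphi$.

This set is convex and increases with $A$. Gaussian measures are log-concave, so the marginal of $f$ is log-concave by the Prékopa–Borell theorem [P, B]. Both assertions thus hold on the lattice, and both pass to the limit $\epsilon\to0$. ∎

The proof uses only Gaussianity and stationary increments, so it also covers every environment of [DEP].

We use two facts about log-concave measures.

- A log-concave real variable has exponential tails at the scale of its standard deviation, and its moments are comparable [B].
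- A log-concave measure on $\mathbb R^n$ satisfies the Poincaré inequality with constant $C\log(n+1)\|\mathrm{Cov}\|_{\rm op}$ (Klartag [K]). Consequently, $1$-Lipschitz functions have exponential tails at the scale of the square root of this constant [GrM].

### 2.4. First consequences

From now on $T$ is large and $N\ge e^{2T}$. Let $A_t$ be the positive graph Laplacian of $\mathbb T$ plus $e^{-2t}$, and write $\varphi^t(w)$ and $f^t(w)$ for the corresponding minimizer and force. A *standard operator* is either $A_t$ with $t\le T$, or the Dirichlet Laplacian of a cube of side at most $Ce^T$ plus a squared mass in $[0,1]$.

**Lemma 2.3.**

(a) For every positive definite $A$, $\operatorname{Std}(g,f)\le C\big(\|g\|_1(g,Ag)\big)^{1/3}$.

(b) Let $A'$ dominate a standard operator and have nonpositive off-diagonal entries and nonnegative row sums. Then the average of its minimizer over a cube of side $e^r\le e^T$ has standard deviation at most $C(1+T-r)$.

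*Proof.* (a) Put $Y=(g,f(0))$, $\varsigma=\operatorname{Std}Y$, $a=(g,Ag)$ and $R=\mathcal E(hg)-\mathcal E(0)+hY$. Then $R\le h^2a/2$ and $\mathbb ER=0$, so $\|R\|_1\le h^2a$. Also $\|R\|_4\le2h\|Y\|_4\le Ch\varsigma$ by (2.1). By (2.2) and Hölder's inequality,
$$h\varsigma^2\le I\|g\|_1+\varsigma\|R\|_2\le I\|g\|_1+Ch\varsigma^2(ha/\varsigma)^{1/3}.$$
Take $h=c\varsigma/a$.

(b) Let $\pi$ be the uniform measure on the cube. Write $A'^{-1}\pi=\sum_kg_k$, where $g_k$ is the integral of $e^{-\tau A'}\pi$ over $\tau\in[4^k,4^{k+1}]$, and the first piece starts at $\tau=0$. The semigroup is sub-Markovian, so $\|g_k\|_1\le4^{k+1}$. Nash's inequality [CKS] and the spectral gap give
$$(g_k,A'g_k)\le C4^k\min(16^{-k},e^{-4r})\exp(-c4^ke^{-2T}).$$
Apply (a) to each $g_k$ and sum. ∎

In particular, for any given set of $e^{CT}$ sites,
$$|\varphi_x(w)-w_x|\le T^3\ \text{ at all these sites, outside an event of probability }e^{-cT^2}.\tag{2.4}$$

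Call $x$ *$\epsilon$-unstable* for $\varphi$ if $\zeta_x(v)\le9\epsilon|v|$ for some $0<|v|\le\epsilon$. Let $\chi$ be a minimizer of another problem with the same disorder, whose mass and source terms at $x$ differ in slope from those of $\varphi$ by at most $\epsilon$. Optimality of $\chi_x$ gives:
$$\text{if }0<\chi_x-\varphi_x\le\epsilon\text{ and }\chi_y-\varphi_y\le\epsilon\text{ for all }y\sim x,\text{ then }x\text{ is }\epsilon\text{-unstable.}\tag{2.5}$$

**Lemma 2.4.** For a standard operator, $k$ given sites are all $\epsilon$-unstable with probability at most $(C\epsilon)^k$.

*Proof.* On each edge touching these sites, replace $(\chi_x-\chi_y)^2$ by $2\chi_x^2+2\chi_y^2$. This increases $A$ and decouples the $k$ sites. It multiplies the determinant by at most $C^k$, since the diagonal of $A^{-1}$ is bounded. By Proposition 2.2(b), it suffices to consider one isolated site.

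An unstable isolated site moves when $w$ changes by $\pm C\epsilon$. By (2.3) and Lemma 2.3(a), the expected value of $|p|$ at the displacement is $O(\epsilon)$. Since $p(0+)>0$, the probability of a move is $O(\epsilon)$. ∎

**Lemma 2.5 (screening).** Let $U\subset\mathbb T$ be a cube of side at most $Ce^T$, let $r\le T$, and let $|u|\le T^4$. Let $\psi^\pm(u)$ be the minimizers in $U$ with mass $e^{-r}$, center $u$ and boundary values $\pm T^5$. If $x$ is at distance at least $T^2e^r/2$ from $\partial U$, then
$$\mathbb E(\psi^+_x-\psi^-_x)\le e^{-cT^2},$$
and $\psi^-_x=\varphi^r_x(u)=\psi^+_x$ outside an event of probability $e^{-cT^2}$.

*Proof.* By (2.1), the mean difference is the massive harmonic extension of $2T^5$. By (2.4) and comparison, $\varphi^r(u)$ lies between $\psi^-$ and $\psi^+$ with the stated probability. Equality follows from (2.5) and Lemma 2.4 with $\epsilon=e^{-c'T^2}$. ∎

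Finally, define
$$P_t(u)=\mathbb E\,p\big(\varphi^t_0(u)-\varphi^t_0(0)\big).$$
By (2.3) with $g\equiv1$, we have $P_t'=\Delta_t$. For $a\le b\le c\le d$, concavity gives
$$p(d-a)+p(c-b)\le p(c-a)+p(d-b).$$
Apply this to the heights at the centers $0\le h\le u\le u+h$ and use (2.1). It follows that $P_t$ is concave on $[0,\infty)$. Hence $\Delta_t$ is nonnegative and nonincreasing there, with integral $I$, and $\Delta_t(u)\le I/u$. Being a covariance, $\Delta_t$ is also positive definite.

## 3. Decoupling of scales

### 3.1. The induction hypothesis

Fix a smooth $g^\circ\ge0$ on $\mathbb R^4$, positive at $0$ and supported in the ball of radius $1/10$. Put $g^r_x=e^{-2r}g^\circ(x/e^r)$. For $\alpha\in[0,1/3)$, consider the following statement.

**Hypothesis $\mathcal H(\alpha)$.** For each $\theta>0$ there is $C$ such that, for large $T$ and $\theta T\le r\le t\le T$,
$$\operatorname{Var}(g^r,f^t)\le CT^{-\alpha},\qquad P_r(T^{-\alpha/2})\le CT^{-3\alpha/2}.$$

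Lemma 2.3 gives $\mathcal H(0)$. **In Sections 3 and 4 we assume $\mathcal H(\alpha)$ and fix $\theta$.** All time parameters lie in $[\theta T/2,T]$, and constants may depend on $\theta$ and $\alpha$.

Let $K$ be a power of two of order $T^{C_0}$, where $C_0$ is a large absolute constant. Let $s\sim T^{1/50}$ be a multiple of $\log2$. Put
$$b=\log K,\quad\bar D=T^{-\alpha},\quad\delta=\bar D^{1/2}\log^2T,\quad\delta_k=s^{k/2}\delta,\quad\varepsilon=\bar Ds^{-1/3}.$$
Note that $\delta\delta_1=o(s\varepsilon)$. A dyadic cube has *level* $t$ if its side is $e^t$.

We write "w.h.p." for "outside an event of probability $O(T^{-100})$". By the moment bounds above, such events change our expectations by $O(T^{-40})$, and we usually omit these terms.

Concavity gives
$$|P_r(u)-P_r(u')|\le C\bar D(|u-u'|+\delta),\qquad\Delta_r(u)\le C\bar D\quad(u\ge\delta).\tag{3.1}$$

On the Fourier shell $e^{-2r}\le A_t(k)\le e^{2-2r}$ we have $A_t(k)|\widehat{g^r}(k)|\ge c$. So the spectral measure of $\varphi^t(w)-w$ gives this shell mass $O(\bar D)$. For the uniform measures on two cubes of sides $R\le R'$ at distance $O(R')$, the squared difference of the Fourier transforms is at most $C\min((|k|R')^2,1,(|k|R)^{-2})$. Summing over shells, the averages of $\varphi^t(w)-w$ over the two cubes satisfy
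$$\operatorname{Var}(\text{difference})\le C\bar D(1+\log(R'/R)).\tag{3.2}$$
Similarly, a single average has variance at most $C\bar D(1+t-\log R)$ when $R\le e^t$.

By log-concavity, such a quantity is $o(\delta)$ if $O(b)$ scales are involved, and $o(\delta_1)$ if $O(s)$ scales are involved, except with probability smaller than any power of $T$.

### 3.2. Comparison with a confined surface

The first lemma says that a surface hardly moves down when it is confined slightly above its own local averages. It does not use $\mathcal H(\alpha)$.

**Lemma 3.1.** Let $A$ be a standard operator with squared mass at most $K^{-2}e^{-2r}$. Let $H$ be its energy and $\varphi=\varphi(0)$. Let $U$ be a cube of side at most $Ce^T$, made of dyadic cubes of side at least $e^r$, and at distance at least $e^r$ from the boundary if there is one. Let $\Pi$ be averaging over dyadic cubes of side $R_0\asymp e^r/K^3$.

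For $0<\mu\le e^{-2r}$, let $\underline\varphi$ be the largest minimizer of
$$H(\chi)+\frac\mu2\sum_{x\in U}\big(\chi_x-(\Pi\varphi)_x-1/T\big)^2$$
among $\chi\le\varphi$. Then $\mathbb E\operatorname{avg}_U(\varphi-\underline\varphi)\le T^{-1000}$.

*Proof.* Put $\Phi(\chi)=\operatorname{avg}_U(\chi-\Pi\chi)^2$ and $e=(H(\underline\varphi)-H(\varphi))/|U|\ge0$. Comparing $\underline\varphi$ with $\varphi$, and using that $\Pi$ is an orthogonal projection, gives
$$e+\frac\mu T\operatorname{avg}_U(\varphi-\underline\varphi)\le\frac\mu2\big(\Phi(\varphi)-\Phi(\underline\varphi)\big).$$
Let $\varphi^\nu$ minimize $H+\frac\nu2|U|\Phi$, and put $\nu_1=K^2e^{-2r}$. Then
$$\Phi(\varphi^{\nu_1})\le\Phi(\underline\varphi)+2e/\nu_1\le\Phi(\underline\varphi)+K^{-2}\Phi(\varphi).$$
It therefore suffices to show that $\mathbb E\Phi(\varphi^\nu)$ takes the same value for $\nu=0$ and $\nu=\nu_1$, up to $K^{-1/4}T^C$.

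Fix one of these values of $\nu$ and a dyadic cube $V\subset U$ of side $R=KR_0$. Put $M=T^2/R$ and $Z(\chi)=R^{-2}(\chi-\Pi\chi)|_V$. Let $\psi$ be the minimizer obtained by further adding $\frac12\sum_{x\in3V}m_x^2\chi_x^2$. Here $m_x^2\ge0$ is chosen so that $m_x^2$, the squared mass of $A$, and $\nu\mathbf 1_U(x)$ add up to $M^2$. Let $\psi^0$ be the minimizer in $3V$ with mass $M$ and zero boundary values. It does not depend on $\nu$.

*Step 1: $\psi$ is close to $\psi^0$.* We have $\|\chi-\Pi\chi\|^2\le\|\chi-\Pi\psi\|^2$, with equality at $\chi=\psi$. So $\psi$ is a minimizer in $3V$ for the mass $M$ and the source $\nu\mathbf 1_U\Pi\psi$. By (2.4), this source is at most $K^{-2}M^2$ in absolute value. Comparison and Lemma 2.5 give $\mathbb E|\psi_x-\psi^0_x|\le CK^{-2}$ on $V$. By interpolation, $\mathbb E(\psi_x-\psi^0_x)^2\le K^{-1}T^C$.

*Step 2: concentration.* Let $j$ be a unit vector supported in $V$ with $\Pi j=0$. Let $g$ be its image under the inverse of the operator of $\psi^0$. The Poincaré inequalities on the small cubes and on $3V$ show that $g$ has energy at most $CR_0^2$ and that $\|g\|_1\le CR^3R_0$. Lemma 2.3(a) gives $\operatorname{Std}(j,\psi^0)\le CRR_0$. With Step 1, $\|\operatorname{Cov}Z(\psi)\|_{\rm op}\le K^{-1}T^C$. By Proposition 2.2(a) and Klartag's theorem,
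$$\mathbb P\Big(\big||Z(\psi)|-\mathbb E|Z(\psi^0)|\big|>K^{-1/4}\Big)\le C\exp(-K^{1/4}T^{-C}).\tag{3.3}$$

*Step 3: removing the mass.* For $x\in3V$ let $h_x(u)=\frac12m_x^2\min(u^2,T^6)$. On the event $\max_{3V}|\varphi^\nu|\le T^3$, the surface $\varphi^\nu$ equals $\psi$ computed in the environment $\eta-h$. Indeed, $\frac12m_x^2u^2-h_x(u)$ is nonnegative and vanishes at $u=\varphi^\nu_x$.

The squared Cameron–Martin norm of $h$ is at most $CR^4M^4T^9=CT^{17}$. By the Cauchy–Schwarz inequality, (3.3) holds for $\varphi^\nu$ with the right side replaced by
$$e^{CT^{17}}\exp(-K^{1/4}T^{-C})+e^{-cT^2}.$$
For large $C_0$ this is smaller than any power of $T$. Thus $\mathbb E|Z(\varphi^\nu)|^2=(\mathbb E|Z(\psi^0)|)^2+O(K^{-1/4}T^C)$. Average over $V$. ∎

Let $B$ have level $t\le t_1$. A deterministic $w$ is *tame* on $B$ if, on $4B$, we have $|w|\le T$, the oscillation of $w$ is at most $1/T$, and $|A_{t_1}w|\le Te^{-2t}$. Constants in $[-T,T]$ are tame, and tameness passes to subcubes.

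**Proposition 3.2.** Let $w$ be tame on $B$, let $\varphi=\varphi^{t_1}(w)$, and let $t-2b\le r\le t-b$. W.h.p.,
$$\varphi^r(\varphi_B-\delta)\le\varphi\le\varphi^r(\varphi_B+\delta)$$
at all but $T^{-100}|B|$ sites of $B$.

*Proof.* Apply Lemma 3.1 to the environment shifted by $w$, with $U=3B$ and $\mu=e^{-2r}-e^{-2t_1}$, and shift back. This gives $\underline\varphi\le\varphi$, which is a subsolution in $3B$ for the mass $e^{-r}$ and the source
$$A_{t_1}w+\mu\big(w+\Pi(\varphi-w)+1/T\big).$$
Let $\mathcal G=(\delta/4)\mathbb Z\cap[-T^4,T^4]$, and choose $u\in\mathcal G\cap[\varphi_B+\delta/2,\varphi_B+\delta]$. By (3.2) and tameness, the source is w.h.p. at most $e^{-2r}u$ throughout $3B$.

Comparison and Lemma 2.5, with a union bound over $\mathcal G$, give $\underline\varphi\le\varphi^r(u)$ on $2B$. So if $\varphi_x>\varphi_x^r(u)$, then (2.5) leaves two possibilities. Either $\varphi-\underline\varphi>T^{-400}$ at $x$ or at a neighbor, or $x$ is $T^{-400}$-unstable for $\varphi^r(u)$. By Lemmas 3.1 and 2.4, the expected fraction of such sites is $O(T^{-390})$, even after summing over $\mathcal G$. Markov's inequality gives the upper bound. The lower bound is symmetric. ∎

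### 3.3. The martingales

Let $\xi_t(u)$ be the average of $\varphi^{t-b}(u)$ over a cube of level $t-s$. Put
$$\Sigma_t(u)=\operatorname{Cov}(\xi_t(u),\xi_t(0)),\qquad V_t(u)=2(\Sigma_t(0)-\Sigma_t(u)),\qquad D_t=\frac{\Sigma_t(0)}{\kappa s}.$$
By (3.2), $D_t\le C\bar D$.

**Proposition 3.3.** In the setting of Proposition 3.2, let also $\varphi'=\varphi^{t_1}(w')$ with $w'$ tame on $B$, and put $Y=\varphi'_B-\varphi_B$. W.h.p.:

(a) $P_r(Y-3\delta)-T^{-90}\le\operatorname{avg}_Bp(\varphi'-\varphi)\le P_r(Y+3\delta)+T^{-90}$.

(b) $\operatorname{avg}_B|\varphi-\varphi_B|\le\mathbb E|\varphi^r_0(0)|+C\delta$.

(c) The average of $(\varphi_{B'}-\varphi_B)(\varphi'_{B'}-\varphi'_B)$ over the subcubes $B'$ of level $t-s$ is $\Sigma_t(Y)+O(\delta\delta_1)$.

*Proof.* Write $\psi=\varphi^r$, taking $r=t-b$ for (c). For $u,u'\in\mathcal G$ consider the observables
$$p(\psi_x(u')-\psi_x(u)),\qquad\psi_x(u)-u,\qquad|\psi_x(u)-u|,\qquad(\psi(u)_{B'}-u)(\psi(u')_{B'}-u').$$
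By Lemma 2.5, each is within $e^{-cT^2}$ in $L^2$ of a function of the disorder within distance $CT^2e^r$. The side of $B$ is at least $Ke^r$. By Chebyshev's inequality, w.h.p. all their averages over $B$ are within $T^{-100}$ of their means, simultaneously for all $u,u'$.

Together with Proposition 3.2, this gives (a). It also gives $\operatorname{avg}_B|\varphi-\psi(u)|\le C\delta$ for the grid point $u$ nearest to $\varphi_B$, and hence (b).

For (c), replace $\varphi_{B'}-\varphi_B$ by $\psi(u)_{B'}-u$, and do the same for $\varphi'$. All four factors are at most $\delta_1$, except on a negligible fraction of the subcubes, so the replacement costs $O(\delta\delta_1)$. Finally, $\xi_t(u+h)-\xi_t(u)$ is nonnegative with mean $h$ when $h\ge0$. Hence $|\Sigma_t(u+h)-\Sigma_t(u)|\le2h\delta_1+T^{-40}$, which controls the rounding to $\mathcal G$. ∎

Taking expectations in (a) and using Jensen's inequality gives
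$$P_t(u)\le P_r(u+3\delta)+T^{-40}\qquad(0\le u\le T,\ r+2b\le t).\tag{3.4}$$

Let $\mathcal T=s\mathbb N\cap[\theta T,T]$, and write $t^-=t-s-b$. Start from a cube whose level is in $s\mathbb N$, choose a uniform point in it, and reveal the cubes containing this point, $s$ levels at a time. *Step $t$* goes from level $t$ to level $t-s$.

Conditionally on $\eta$, the averages $\varphi_B$ and the *gaps* $Y=\varphi'_B-\varphi_B$ along this sequence are exact martingales. W.h.p., their increments are at most $\delta_1$, and their conditional variances at step $t$ are
$$\kappa sD_t+o(s\varepsilon)\qquad\text{and}\qquad V_t(Y)+o(s\varepsilon),\tag{3.5}$$
respectively. After step $t$, Proposition 3.3(a) applies with $r=t^-$.

## 4. The renormalization step

### 4.1. Covariance of one step

**Lemma 4.1.** Let $t\in\mathcal T$ and $0\le u\le T/2$.

(a) $\Sigma_t(u)\ge\kappa s(\Delta_{t^-}(u+\delta_2)-\varepsilon)$. If $u\ge2\delta_2$, then also $\Sigma_t(u)\le\kappa s(\Delta_{t^-}(u-\delta_2)+\varepsilon)$.

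(b) $P_r(\delta)\le C\delta(D_t+\varepsilon)$ for some $r\in[t-2s,t]$.

*Proof.* We work with the operator $A=A_{t-b}$. Let $\pi$ be the uniform measure on the cube of level $t-s$ at the origin, and put $g=A^{-1}\pi$. Then $\xi_t(u)-u=(g,f(u))$. Define
$$Q_x(a)=\mathbb E\,p\big(\varphi_x(u+ag)-\varphi_x(0)\big).$$
By (2.3), $\Sigma_t(u)=\sum_xg_xQ_x'(0)$. By monotonicity, $Q_x'\ge0$.

*Step 1: reduction to finite differences.* Take a smooth dyadic partition of unity $(\chi_j)$, with $\chi_j$ supported where $|x|\asymp2^j$. Retain the indices with $K^2e^{t-s}\le2^j\le e^t/K^2$. On their supports $g_x=(1+O(1/K))/(4\pi^2|x|^2)$, so
$$\sum_j\sum_x\chi_j(x)g_x^2=\kappa s+O(b).$$
The remainder of $g$ is dominated by a combination of translated bumps $g^r$ with total weight $O(b)$. By $Q_x'\ge0$, $\mathcal H(\alpha)$ and the Cauchy–Schwarz inequality, it contributes $O(b\sqrt s\,\bar D)=o(s\varepsilon)$.

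Put $a_j=T^{-2}4^j$. By (2.3) and (2.1),
$$\sum_x\chi_jg_xQ_x'(a)=\mathbb E\big[(\chi_jg,f(-ag))(\xi_t(u)-u)\big].$$
For $0\le a\le a_j$, the field $\varphi(0)-\varphi(-ag)$ is nonnegative with mean $ag$. Therefore
$$\mathbb E|(\chi_jg,f(0)-f(-ag))|\le2a_j(|A(\chi_jg)|,g)\le CT^{-2}.$$
So replacing $Q_x'(0)$ by $(Q_x(a_j)-Q_x(0))/a_j$ costs $O(T^{-2}\delta_1)$ for each $j$.

Cover the support of $\chi_j$ by dyadic cubes $B$ of side $2^j/K$. For such a cube put
$$h=a_jg_B\asymp T^{-2},\qquad q_B(u)=h^{-1}\operatorname{avg}_B\big(Q_x(a_j)-Q_x(0)\big).$$
We have shown that
$$\Sigma_t(u)=\kappa s\,\langle q_B(u)\rangle+o(s\varepsilon),\tag{4.1}$$
where $\langle\cdot\rangle$ is a weighted average over the pairs $(j,B)$. The fields $u+ka_jg$ with $|k|h\le T/4$ are tame on $B$, and their sources agree on $4B$ for all $k$.

*Step 2: telescoping.* Fix $x\in B$, and write $X_k=\varphi_x(ka_jg)$ and $X_k'=\varphi_x(u+ka_jg)$. By (2.1), for every $k$,
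$$Q_x(a_j)-Q_x(0)=\mathbb E\big[p(X'_k-X_{k-1})-p(X_k'-X_k)\big].$$
By concavity, the bracket is nonincreasing in $X_k'$ on $[X_k,\infty)$. Sum over $1\le k\le n$. Replace $X'_k$ by $X_n'$ for a lower bound, and by $X_0'$ on the event $X_0'\ge X_n$ for an upper bound. Both sums telescope:
$$Q_x(na_j)-Q_x(0)\le n\big(Q_x(a_j)-Q_x(0)\big)\le Q_x(0)-Q_x(-na_j)+nI\,\mathbb P(X_0'<X_n).\tag{4.2}$$

*Step 3: proof of (a).* Choose $n$ with $|nh-\delta_2|\le h$. On a subcube of $B$ of level $t-s$, the average of each surface involved is w.h.p. within $\delta_1$ of its mean. Proposition 3.3(a) and (3.1) give
$$\operatorname{avg}_BQ_x(ka_j)=P_{t^-}(u+kh)+O(\bar D\delta_1),\qquad k\in\{0,\pm n\}.$$
If $u\ge2\delta_2$, Proposition 3.2 shows that $\operatorname{avg}_B\mathbb P(X_0'<X_n)=O(T^{-100})$. Insert these estimates into (4.2) and (4.1). Concavity of $P_{t^-}$ and $\bar D\delta_1/\delta_2=o(\varepsilon)$ give (a).

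*Step 4: proof of (b).* Take $u=0$ and $|nh-10\delta|\le h$, and consider the gap between $\varphi(na_jg)$ and $\varphi(0)$. Its average over the cube of side $\sqrt K2^j$ centered at the origin is nonnegative and has mean $O(\delta/K)$. By (3.2), its average over $B$ is therefore at least $7\delta$ w.h.p. Proposition 3.3(a) on $B$ and (4.2) give $q_B(0)\ge cP_r(\delta)/\delta-T^{-30}$ for some $r\in[t-2s,t]$. Now use (4.1). ∎

### 4.2. No excess force

Lemma 4.1 does not bound $D_t$ from above. Shocks that cluster below the resolution $\delta_2$ could contribute to it without being visible in $\Delta$. We show that such an excess destroys itself. It makes small gaps diffuse until they collapse or become large, and large gaps carry no excess.

For $t\in\mathcal T$, put
$$\tilde D_t=P_{t^-}(\delta_3)/\delta_3,\qquad\hat D_t=\min\{\tilde D_r:r\in\mathcal T,\ r\le t\}.$$
Then $\hat D$ is nonincreasing. By (3.4) and (3.1), $\hat D_t\le\tilde D_t\le\hat D_t+C\varepsilon$.

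**Lemma 4.2.** $\displaystyle\sum_{t\in\mathcal T}s(D_t-\hat D_t)_+\le CT\varepsilon$.

*Proof.* Put $e_t=s(D_t-\hat D_t-C_1\varepsilon)_+$, with $C_1$ large. By Lemma 4.1(a) and (3.5), a gap in $[2\delta_3,T/2]$ has conditional variance at least $\kappa e_t$ at step $t$. We claim that
$$\sum_{t'\le r<t}e_r\ge T\varepsilon/s\quad\Longrightarrow\quad D_t\le\hat D_{t'}+C\varepsilon.\tag{4.3}$$

By (4.1), it suffices to bound $q_B(0)$. Put $J=(T\bar D)^{1/2}/s$, and choose $n=O(\log T)$ with $J/2<2^nh\le J$. Consider the ordered surfaces $\varphi(ka_jg)$ for $0\le k\le2^n$. Run their martingales from a uniform subcube of $B$ of level $t-s$ through step $t'$.

Each dyadic subinterval of $[0,2^n]$ has a nonnegative gap, and gaps are additive. The total gap has mean $2^nh$. We call the unit intervals *leaves*.

*Step 1: small gaps carry little mass.* Since $T\varepsilon/s=J^2s^{2/3}$, we can split the steps into $n+1$ consecutive stages, each with $\sum e_r\ge J^2$. The whole interval is *tested* in the first stage. A tested interval *survives* if its gap exceeds $2\delta_3$ throughout the stage. In that case its two halves are tested in the next stage.

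Suppose that a tested gap starts its stage at $Y$, and stop it when it leaves $(2\delta_3,J)$. It exits upward with probability at most $Y/J$. Its stopped second moment is at most $2JY$, so it fails to exit with probability at most $2Y/(\kappa J)$. Thus it survives with probability at most $CY/J$.

By additivity, the expected number of survivors in each stage is $O(1)$. So the expected number of tests is $O(\log T)$. A gap that fails its test is at most $2\delta_3$ at a stopping time, so its conditional expected final value is at most $2\delta_3$. Every leaf with a small final gap lies in an interval that failed. Hence, at the end,
$$\mathbb E\sum_{\rm leaves}Y\mathbf 1_{\{Y\le2\delta_3\}}\le C\delta_3\log T.\tag{4.4}$$

*Step 2: from gaps to forces.* Let $X\ge0$ be the difference of the two surfaces of a leaf, and $Y$ its average over the final cube. If $Y>2\delta_3$, Proposition 3.3(a) and concavity give
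$$\operatorname{avg}p(X)\le(\tilde D_{t'}+C\varepsilon)Y+T^{-90}.$$

For smaller gaps we use stickiness. The two sources agree near the cube. By uniqueness of minimizers, $\{X>0\}$ has no component of fewer than $k=6000$ sites there. By (2.5), if $X_x>0$, then either $X_y>T^{-1/20}$ for some $y$ within distance $k$ of $x$, or $x$ lies in a connected set of $k$ sites that are $T^{-1/20}$-unstable. Lemma 2.4 then gives, w.h.p.,
$$\operatorname{avg}p(X)\le CT^{1/20}Y+T^{-90}.$$

By (2.1), each leaf has $\mathbb E\operatorname{avg}p(X)=hq_B(0)$. Summing over the leaves and using (4.4),
$$q_B(0)\le\tilde D_{t'}+C\varepsilon+CT^{1/20}\delta_3\log T/J.$$
The last term is $O(T^{-2/5}\log^3T)$. It is $o(\varepsilon)$ because $\varepsilon\ge cT^{-0.34}$. This proves (4.3).

*Step 3: summation.* Divide $\mathcal T$ into $O(s)$ windows of length $T/s$. Call a window *hot* if its sum of $e_r$ is at least $T\varepsilon/s$. The other windows and the first hot window contribute $O(T\varepsilon)$ in total.

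For any later hot window, apply (4.3) with $t'$ the start of the preceding hot window. Its contribution is at most $T/s$ times the sum of $C\varepsilon$ and the decrease of $\hat D$ from $t'$ to the end of the window. These time intervals overlap at most twice, and $\hat D\le C\bar D$. The total is $O(T\varepsilon)$. ∎

### 4.3. Dissipation

Below, $C_*$ denotes constants that depend only on $I$.

**Lemma 4.3.** For $10\delta_2\le u\le T^{1/2}$,
$$\sum_{t\in\mathcal T}s\big(\Delta_{t^-}(u)-\Delta_{t^-}(2u)\big)^2\le C_*u+CT\bar D\varepsilon.$$

*Proof.* Put $\vartheta_t=\Delta_{t^-}(u)-\Delta_{t^-}(2u)$ and $e_t=s(\vartheta_t-C_1\varepsilon)_+$. By (2.1) and the triangle inequality, $V_t(v)\ge V_t(8v)/64$. Lemma 4.1(a) then shows that a gap in $[u/2,4u]$ has conditional variance at least $c_*e_t$ at step $t$, with $c_*>0$ absolute.

Split $\mathcal T$ into consecutive *runs* on which $\sum e_t\in[C_2u^2,(C_2+1)u^2]$, except that the last run may have a smaller sum. Here $C_2$ is a large absolute constant. There are at most $CT\bar D/u^2$ complete runs. Put $v=3u/2$ and $\Psi(t)=P_{t^-}(v)$.

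Consider a run other than the last four. Let $t^*$ maximize $\vartheta$ on it, and let $t''$ be the end of the next run. Follow the gap between the surfaces centered at $v$ and $0$, with mass parameter $(t''+2s)^-$, from level $t''$ through step $t^*$. It has mean $v$ and starts within $2\delta_1$ of $v$.

By the second moment, the gap leaves $(u/2,4u)$ with probability at least $0.99$. By the martingale property, it exits on each side with probability at least $1/4$. On one of the two sides, $P_{(t^*)^-}$ lies at least $u\vartheta_{t^*}/4$ below its tangent at $v$. Proposition 3.3(a), optional stopping and Jensen's inequality give
$$\tfrac1{16}u\vartheta_{t^*}\le\Psi(t^*)-\Psi(t''+2s)+C\bar D\delta.$$

The intervals $[t^*,t''+2s]$ of every fourth run are disjoint. Also $0\le\Psi\le I$, and by (3.4) the function $\Psi$ increases by at most $C\bar D\delta$ across any time interval. For the last four runs we use $u\vartheta\le I$. Altogether,
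$$\sum_te_t\vartheta_t\le C_*u^2\sum_{\rm runs}\vartheta_{t^*}\le C_*u+CT\bar D^2\delta/u.$$
Since $\delta/u\le1/s$ and $s\vartheta_t^2\le e_t\vartheta_t+Cs\varepsilon\bar D$, the lemma follows. ∎

Put $\varepsilon'=\bar Ds^{-1/7}$. Sum Lemma 4.3 over dyadic values of $u$ using Minkowski's inequality. By (3.1) and Lemma 4.1(a),
$$\hat D_t\le\Delta_{t^-}(20\delta_2)+C\varepsilon,\qquad D_t\ge\Delta_{t^-}(\delta_2)-\varepsilon.$$
Combining these with Lemma 4.2 and the Cauchy–Schwarz inequality, we obtain
$$\sum_{t\in\mathcal T,\ t\le\tau T}s\,|D_t-\Delta_{t^-}(u)|\le C_*\sqrt{\tau Tu}+CT\varepsilon'\qquad(20\delta_2\le u\le T^{1/2}).\tag{4.5}$$

### 4.4. Closing the induction

**Proposition 4.4.** $\mathcal H(\alpha)$ holds for every $\alpha<1/3$.

*Proof.* Assume $\mathcal H(\alpha)$ and put $\gamma=\min(1/3,\alpha+1/350)$. By (4.5) with $u=T^{1/3}$, some $t\in\mathcal T$ with $t\le2\theta T$ has $D_t\le CT^{-\gamma}$. Lemma 4.1(b), (3.4) and concavity then give
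$$P_r(\delta)\le C\delta T^{-\gamma}\qquad(3\theta T\le r\le T).\tag{4.6}$$

Let $4\theta T\le r\le t\le T$. Put $g=g^r$ and $\bar g=A_t^{-1}|A_tg|$, so that $\bar g\le Ce^{-2r}$. Put also $h=T^{-\gamma/2}$ and $a=he^{2r}$. For $0\le a'\le a$, comparison places both $\varphi^t(a'g)$ and $\varphi^t(0)$ between $\varphi^t(-a\bar g)$ and $\varphi^t(a\bar g)$. Hence $\mathbb E|(g,f(a'g)-f(0))|\le Ch$. Also $|(g,f(0))|\le\delta$ w.h.p. Integrating (2.3) over $[0,a]$ gives
$$\operatorname{Var}(g,f)\le\frac1a\sum_xg_x\,\mathbb E\,p\big(\varphi_x(a\bar g)-\varphi_x(0)\big)+Ch\delta.$$

The field $a\bar g$ is tame on cubes of side comparable to $e^r/K$. By Proposition 3.3(a), Jensen's inequality and (4.6), the first term is at most $C\delta T^{-\gamma}/h$. So
$$\operatorname{Var}(g,f)\le CT^{-(\alpha+\gamma)/2}\log^2T.$$
Since $\theta$ is arbitrary, this and (4.6) give $\mathcal H(\alpha')$ for all $\alpha\le\alpha'<(\alpha+\gamma)/2$. Iterate, starting from $\mathcal H(0)$. ∎

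## 5. The limiting flow

Fix $\alpha=0.332$, so that $\varepsilon'=o(T^{-1/3})$. From (4.5) and $\Delta_t(u)\le I/u$, for all $v>0$ and $\theta\le\tau_1<\tau_2\le1$,
$$\limsup_{T\to\infty}T^{-2/3}\sum_{t\in\mathcal T\cap[\tau_1T,\tau_2T]}sD_t\le C_*\sqrt{\tau_2v}+\frac{I(\tau_2-\tau_1)}v.\tag{5.1}$$
Optimizing in $v$, the left side is at most $C_*\tau_2^{2/3}$, and it tends to zero with $\tau_2-\tau_1$.

By (3.5), (5.1) and Proposition 3.3(b),
$$\mathbb E|\varphi_0^T(0)|\le\mathbb E|\varphi_0^r(0)|+CT^{1/3}$$
for some $r\in[T/3,T/2]$. Iterating and using log-concavity, we get
$$\mathbb E\,\varphi^t_0(0)^2\le Ct^{2/3}\qquad(t\ge1).\tag{5.2}$$

### 5.1. Derivation of the flow equation

**Lemma 5.1.** Every sequence $T\to\infty$ has a subsequence along which $P_{\tau T}(T^{1/3}v)$ converges locally uniformly on $(0,1]\times(0,\infty)$. Write $\mathsf P_\tau(v)$ for the limit, and put
$$\mathsf\Delta_\tau=\mathsf P_\tau',\qquad\mathsf D_\tau=\mathsf\Delta_\tau(0+),\qquad\sigma_\tau=\mathsf D_\tau-\mathsf\Delta_\tau .$$

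(a) $\mathsf P_\tau(v)\le C\tau^{-1/3}v$ and $0\le I-\mathsf P_\tau(v)\le C\tau^{2/3}v^{-2}$.

(b) Each $\mathsf\Delta_\tau$ is continuous.

(c) For every $\theta$, $\sum_{t\in\mathcal T}(s/T)\,|T^{1/3}D_t-\mathsf D_{t/T}|\to0$.

(d) $\partial_\tau\mathsf P=\kappa\sigma\,\partial_v\mathsf\Delta$ as measures on $(0,1)\times(0,\infty)$.

*Proof.* Concavity gives equicontinuity in $v$. For $\tau<\tau'$, follow the gap between $\varphi^{\tau'T}(vT^{1/3})$ and $\varphi^{\tau'T}(0)$ down to level $\tau T+O(s)$, and rescale it by $T^{-1/3}$. By (3.5) and (5.1), its mean square displacement is small when $\tau'-\tau$ is small. Proposition 3.3(a) then gives asymptotic equicontinuity in $\tau$. So a continuous limit exists along a subsequence. It is concave in $v$ and, by (3.4), nonincreasing in $\tau$.

By (3.1) and Lemma 4.1(a), $P_{t^-}(u)\le C\bar D\delta_2+u(D_t+\varepsilon)$. Averaging over $t\in[\tau T/2,\tau T]$ and using (5.1) gives the first bound in (a). The second follows from (5.2) and Chebyshev's inequality.

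The even extension of $\mathsf\Delta_\tau$ is bounded. It is also positive definite as a distribution, being a limit of covariances. By the Bochner–Schwartz theorem, it is the Fourier transform of a finite measure. This proves (b).

By concavity, $T^{1/3}\Delta_{\tau T}(T^{1/3}v)\to\mathsf\Delta_\tau(v)$ locally uniformly on $(0,1]\times(0,\infty)$. Taking $u=vT^{1/3}$ in (4.5) and letting $v\to0$ gives (c).

By (3.5), Lemma 4.1(a) and (c), the rescaled gap martingales are tight. Every limit is a continuous nonnegative martingale $Y$, running backward in time from $Y_{\tau'}=v$, whose quadratic variation grows at rate $2\kappa\sigma_\tau(Y_\tau)$. Near $Y=0$ we use the lower bound in Lemma 4.1(a), which is valid for all $u\ge0$. Proposition 3.3(a) gives
$$\mathsf P_{\tau'}(v)=\mathbb E\,\mathsf P_\tau(Y_\tau).$$

Let $\chi\in C_c^\infty(0,\infty)$, let $\tau'=\tau+h$, and let $\gamma_\tau=-\partial_v\mathsf\Delta_\tau$, a finite measure. Writing $\mathsf P_\tau(v)=\mathsf D_\tau v-\int(v-z)_+\gamma_\tau(dz)$, we get
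$$\int\chi\,(\mathsf P_\tau-\mathsf P_{\tau+h})\,dv=\int\gamma_\tau(dz)\int\chi(v)\,\mathbb E\big[(Y_\tau-z)_+-(v-z)_+\big]dv.$$
The increment $Y_\tau-v$ is sub-Gaussian at scale $\sqrt h$, so the inner integral is $O(h)$. Thus $\int\chi\mathsf P_\tau$ is locally Lipschitz in $\tau$.

The monotone function $\mathsf D$ is continuous at all but countably many $\tau$. At such a $\tau$, and for $v=z+O(\sqrt h)$, the variable $(Y_\tau-v)/\sqrt h$ is asymptotically $\mathcal N(0,2\kappa\sigma_\tau(z))$. For centered $G$ we have $\int(\mathbb E(G+a)_+-a_+)\,da=\frac12\mathbb EG^2$. So the inner integral divided by $h$ tends to $\kappa\chi(z)\sigma_\tau(z)$. This proves (d). ∎

Since $\sigma$ is continuous and monotone in $v$, equation (d) is the integrated form of (1.1).

### 5.2. Uniqueness

The profile $y$ satisfies
$$(1-y)y'=-vy,\qquad y''=\frac{y\,(v^2-(1-y)^2)}{(1-y)^3}>0,\qquad y''(0+)=\frac23 .$$
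The first identity shows that $\Delta^*$ solves (d). Let $P^*,D^*,\sigma^*$ be the associated functions.

**Lemma 5.2.** In Lemma 5.1, $\mathsf\Delta=\Delta^*$.

*Proof.* Put $z=\mathsf\Delta-\Delta^*$, $d=\mathsf D-D^*=z(0)$ and $L(\tau)=\int_0^\infty|z|$. Then $\sigma-\sigma^*=d-z$ and $\int_0^\infty z=0$.

*Step 1: contraction in $L^1$.* We use Kato's method. Convolve the even extension of $\mathsf\Delta$ with a symmetric decreasing kernel of width $\epsilon$. The result satisfies
$$\partial_\tau\mathsf\Delta_\epsilon=\kappa(\sigma_\epsilon\mathsf\Delta_\epsilon')'.$$
Here $\sigma_\epsilon(v)\ge0$ is a weighted average of values of $\sigma$ within distance $\epsilon$ of $v$, and $\mathsf\Delta_\epsilon'(0)=0$. Thus $\sigma_\epsilon\to\sigma$ uniformly for each $\tau$.

Let $\beta$ be smooth, convex and Lipschitz with $\beta(0)=0$, and put $z_\epsilon=\mathsf\Delta_\epsilon-\Delta^*$. Both fluxes vanish at $v=0$, so
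$$\frac d{d\tau}\int_0^\infty\beta(z_\epsilon)=-\kappa\int_0^\infty\beta''(z_\epsilon)z_\epsilon'\big(\sigma_\epsilon z_\epsilon'+(\sigma_\epsilon-\sigma^*)(\Delta^*)'\big).$$
Discard the nonpositive term. We have $\sigma_\epsilon-\sigma^*=d-z_\epsilon+o(1)$ uniformly, and $\int|z_\epsilon'|$ is bounded.

Put $\Theta(a)=\beta(d)-\beta(a)-\beta'(a)(d-a)\ge0$. Then $\Theta'(a)=-\beta''(a)(d-a)$ and $\Theta(z(0))=0$. Integrating by parts and letting $\epsilon\to0$ gives, in the sense of distributions,
$$\frac d{d\tau}\int_0^\infty\beta(z)\le-\kappa\int_0^\infty\Theta(z)(\Delta^*)''.$$
Letting $\beta$ tend to the absolute value, we obtain
$$\frac{dL}{d\tau}\le-2\kappa|d|\int_{\{zd<0\}}(\Delta^*)''.\tag{5.3}$$

*Step 2: $d$ is small near $\tau=0$.* Suppose that $L(\tau_0)>0$. Then $L(\tau)\ge L(\tau_0)$ for $\tau\le\tau_0$. When $d\ne0$, the set $\{zd<0\}$ carries half of $\int|z|$. By Lemma 5.1(a), $|z|\le C\tau^{-1/3}$ and $\int_{R\tau^{1/3}}^\infty|z|\le C/R^2$.

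So, for a fixed large $R$, this set has measure at least $c\tau^{1/3}$ inside $[0,R\tau^{1/3}]$. On that interval $(\Delta^*)''\ge c/\tau$. Since $L\le2I$, (5.3) gives
$$\int_0^{\tau_0}|d|\,\tau^{-2/3}\,d\tau<\infty.\tag{5.4}$$

*Step 3: conclusion.* The difference $q=\mathsf P-P^*$ satisfies $\partial_\tau q=-\frac\kappa2(\sigma^2-\sigma^{*2})'$. It vanishes at $v=0$ and at infinity. Hence
$$\frac d{d\tau}\int_0^\infty q^2=\kappa\int_0^\infty z(d-z)(\sigma+\sigma^*)\le C|d|\tau^{-1/3}.$$
By Lemma 5.1(a), $\int q_\tau^2\to0$ as $\tau\to0$. With (5.4), this gives $\int q_\tau^2=o(\tau^{1/3})$.

Thus $\mathsf P_\tau(\tau^{1/3}\cdot)\to P_1^*$. By concavity the derivatives converge, and by Scheffé's lemma $L(\tau)\to0$. This contradicts $L(\tau)\ge L(\tau_0)>0$. ∎

### 5.3. Proofs of the main theorems

*Proof of Theorem 1.2.* Lemmas 5.1 and 5.2 at $\tau=1$ give $T^{1/3}\Delta_T(T^{1/3}v)\to\Delta_1^*(v)$ for $v\ne0$, along any choice of $N\ge e^{2T}$. Monotonicity makes the convergence uniform away from zero. The integrals agree, so it also holds in $L^1$. ∎

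*Proof of Theorem 1.3.* Let $\tau>0$, and follow the averages of $\varphi^T(0)$ from level $T-O(s)$ to level $\tau T+O(s)$. The initial value and the increments are $o(T^{1/3})$. By (3.5) and Lemmas 5.1(c) and 5.2, the total conditional variance divided by $T^{2/3}$ converges in probability to
$$\kappa\int_\tau^1D^*_a\,da=\int_\tau^1\frac{\ell_a^2}{3a}\,da=\frac{\ell_1^2}2(1-\tau^{2/3}).$$
The martingale central limit theorem gives the limit law. By (3.2), rounding the side of the cube has no effect.

For $\tau=0$, Proposition 3.3(b) and (5.2) show that the height at the random point differs from the average at level $\theta T+O(s)$ by at most $C(\theta T)^{1/3}$ in $L^1$. Let $\theta\to0$. Convergence of moments follows from log-concavity. ∎

*Proof of Theorem 1.1.* Put $T=\log L$. Consider the dyadic cubes $B$ of a fixed side $e^t\asymp L/K$ with $5B\subset\Lambda_L$. They cover all but a fraction $O(1/K)$ of the box. Put $r=t-b$, and use the same disorder on $\Lambda_L$ and on a torus containing it.

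By Lemma 2.3(b), $|\Pi\varphi^{\Lambda_L}|\le\log^3T$ on $3B$ w.h.p. Lemma 3.1 applies to the Dirichlet Laplacian, so the proof of Proposition 3.2 gives
$$\varphi^r(-2\log^3T)\le\varphi^{\Lambda_L}\le\varphi^r(2\log^3T)$$
w.h.p. at all but $T^{-100}|B|$ sites of $B$. Hence
$$\mathbb E|\varphi^{\Lambda_L}_x-\varphi^r_x(0)|\le C\log^3T$$
outside a deterministic set of density at most $T^{-3}$.

Since $r/T\to1$, Theorem 1.3 gives the limit law, and log-concavity gives the moments. The remaining sites have variance $O(T^2)$ by Lemma 2.3(b), so they do not affect the averaged second moment. ∎
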